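\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]

\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Ker}{Ker}

\def\proof{\smallskip\noindent{\it Proof.} }
\newcommand{\qed}{\hspace{0.1in}\rule{1.5mm}{3.5mm}\medskip}

\title{$L^2$-Betti numbers over torsion-free groups\\ can be irrational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finite simplicial complex with torsion-free fundamental
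group and an irrational $L^2$-Betti number. Thus the strong Atiyah
conjecture fails for torsion-free groups, already over $\Q$. The same
geometry shows that Betti numbers are not testable on unimodular random
complexes.
\end{abstract}

\section{Introduction}
Elek \cite{Elek} showed that the normalized Betti numbers of a finite
complex of bounded degree can be estimated from its local statistics.
His argument goes back to the approximation theorem of L\"uck
\cite{Lueck1}: along a residual tower of coverings of a finite complex
$K$, these numbers tend to the $L^2$-Betti numbers
$b_i^{(2)}(\widetilde K)$. The latter are defined for every finite
complex. Which values can they take? Atiyah \cite{Atiyah} asked whether
they can be irrational. The strong Atiyah conjecture
\cite[Chapter 10]{Lueck2} predicts that they are integers if
$\pi_1(K)$ is torsion-free. In terms of matrices, it says that for a
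torsion-free group $G$ and a matrix $A$ over $\Z[G]$, the kernel of $A$
on $\ell^2(G)^n$ has integer von Neumann dimension $\dim_G\Ker A$.
We disprove this.

\begin{theorem}\label{t1}
There is a finite simplicial complex $K$ such that $\pi_1(K)$ is
torsion-free and $b_3^{(2)}(\widetilde K)$ is irrational.
\end{theorem}

The main step is the following.

\begin{theorem}\label{t2}
There are a torsion-free hyperbolic group $\Gamma$, a central extension
$G$ of $\Gamma$ by $\Z$ and a matrix $A$ over $\Z[G]$ such that
$\dim_G\Ker A\notin\Z$.
\end{theorem}

The conjecture holds for free groups and torsion-free elementary
amenable groups \cite{Linnell}, for virtually compact special groups
\cite{Schreve} and for locally indicable groups \cite{JL}; see \cite{FN}
for recent cases. For groups with arbitrarily large finite subgroups, an
unexpected rational value was found in \cite{GLSZ}. Irrational values
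were found by Austin \cite{Austin}, and then in \cite{Grab,LW,PSZ}. All
these examples are built from the idempotents of finite subgroups.
Torsion-free groups with zero divisors in positive characteristic
\cite{OAI1,Ivanov}, or with a nontrivial projection in the reduced
$C^*$-algebra \cite{OAI2}, were announced recently. These results do not
concern $\ell^2$-kernels of integer matrices, and we do not use them.

The idea is to make a finite matrix compute a space of holomorphic
sections. We take a compact quotient $X$ of the complex $2$-ball with
two disjoint divisors $Z$ and $E$, where $Z^2>0$. Dehn filling gives an
infinite covering $Y$ of $X$ in which every irreducible component of
$Z$ stays compact. Sections of a line bundle on a thickening of these
curves are then the solutions of a finite linear system over a group
ring. By a Lefschetz type argument they extend to $Y$, where the
$L^2$-index theorem counts them. On $Y$ we may also twist by any
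\emph{real} multiple $tE$. The answer is a non-constant quadratic
polynomial in $t$, and this is incompatible with the conjecture.

The surface is due to Hirzebruch \cite{Hirz}. Twisting by real powers of
a line bundle is an idea of Gromov \cite{Gromov}. Chains of compact
curves in infinite coverings, and Lefschetz theorems for coverings, were
studied by Nori \cite{Nori}, Bogomolov and Katzarkov \cite{BK}, and
Napier and Ramachandran \cite{NR}. We pass from Theorem \ref{t2} to
Theorem \ref{t1} by percolation on a tree, in the manner of Lehner and
Wagner \cite{LW}.

The construction also marks the limit of Elek's theorem. For a unimodular
random rooted complex $(K,o)$ of bounded degree \cite{AL}, let $P_i$ be
the projection onto the harmonic $\ell^2$-chains of degree $i$, and put
$$\beta_i(K)=\frac1{i+1}\,\mathbb E\sum_{\sigma\ni o}
\langle P_i\sigma,\sigma\rangle\,,$$
where $\sigma$ runs over $i$-simplices. For a finite complex with a
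uniform root this is the normalized Betti number tested in \cite{Elek}.

\begin{theorem}\label{t3}
There are unimodular random complexes $K^n$ and $K$ with a common degree
bound such that $K^n$ converges locally to $K$, but $\beta_3(K^n)$ does
not converge to $\beta_3(K)$.
\end{theorem}

So no tester works for all unimodular complexes. The determinant
inequality behind \cite{Elek,Lueck1} was shown to fail for general groups
in \cite{OAI3}, but the operator there is invertible and gives no jump of
a kernel.

We make no claim about zero divisors in $\C[G]$, about the Atiyah
conjecture for sofic groups, or about an analogue of Theorem \ref{t3}
for sequences of groups.

\section{Hirzebruch's surface}
Let $S$ be the blow-up of the projective plane at four rational points in
general position. The four exceptional curves and the six joining lines
give ten $(-1)$-curves on $S$. Their sum is a normal crossing divisor of
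class $-2K_S$, and $-K_S$ is ample. Let $R$ be one of the exceptional
curves, and let $D_S$ be the sum of the six curves disjoint from $R$.
These six form a hexagon, so $D_S$ is nef. We have
$$K_S=R-D_S,\qquad D_S^2=6,\qquad R^2=-1\,.$$

Adjoin to the function field of $S$ the fifth roots of the quotients of
the six linear forms, and let $X_0$ be the normalization of $S$ in this
field. By \cite{Hirz}, $X_0$ is smooth and $X_0\to S$ is a Galois
covering of degree $5^5$ branched along the ten curves. Near them it has
the form $(x,y)\mapsto(x^5,y)$ or $(x,y)\mapsto(x^5,y^5)$. The canonical
class is ample and $c_1^2=3c_2$. By Yau's theorem \cite{Yau},
$X_0=\B/\pi_0$, where $\B\subset\C^2$ is the unit ball and $\pi_0$ is a
torsion-free cocompact lattice in $\mathrm{PU}(2,1)$.

\begin{lemma}\label{surface}
Let $X\to X_0$ be a connected unramified covering of degree $n$, and put
$\nu=125n$. Let $Z,E\subset X$ be the reduced preimages of $D_S$ and $R$.
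\begin{enumerate}
\item[(a)] $X$, $Z$ and $E$ are defined over $\overline\Q$. The divisor
$Z$ has simple normal crossings, $E$ is smooth, and $Z\cap E=\emptyset$.
\item[(b)] Numerically $K_X=3(Z-E)$. Moreover $Z^2=6\nu$, $E^2=-\nu$ and
$\chi(\cO_X)=5\nu$.
\item[(c)] $Z-bE$ is a K\"ahler class for every real $0<b\le1$.
\item[(d)] The preimage in $\B$ of an irreducible component of $Z+E$ is a
disjoint union of complex geodesics.
\end{enumerate}
\end{lemma}

\proof
Finite unramified coverings of a variety over $\overline\Q$ are defined
over $\overline\Q$. The rest of (a) is clear from the local forms.

The pullbacks of $D_S$ and $R$ are $5Z$ and $5E$, which gives the
self-intersections. By the ramification formula $K_X$ is numerically the
pullback of $K_S+\frac45(-2K_S)=\frac35(D_S-R)$. Hence $K_X^2=45\nu$, and
Noether's formula gives $\chi(\cO_X)=K_X^2/9$.

The class $D_S-bR=b(-K_S)+(1-b)D_S$ is ample, and so is its pullback by a
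finite map. This is (c).

In $X_0$, each curve of (d) is a component of the fixed set of an
automorphism. Automorphisms are isometries of the ball metric, so the
curve is totally geodesic. \qed

\section{Dehn filling and a central extension}
Call the complex geodesics lying over $Z$ and $E$ the $Z$-discs and the
$E$-discs. They do not depend on $X$. Pick one disc from each
$\pi_0$-orbit, and let $H_1,\dots,H_r\le\pi_0$ be their stabilizers.
These are quasiconvex surface groups in the hyperbolic group $\pi_0$.
If $g\neq1$ preserved two different discs, its axis would lie in both.
This is impossible, since two complex geodesics have at most one common
point. So the family $\{H_i\}$ is malnormal, and $\pi_0$ is hyperbolic
relative to it \cite[Theorem 7.11]{Bowditch}.

We use the following form of the Dehn filling theorem. Parts (a) and (b)
are due to Osin \cite{Osin} and to Groves and Manning \cite{GM}. Part (c)
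is the Cohen--Lyndon property, proved in \cite{Sun}; see also \cite{GMS}.

\begin{propo}\label{filling}
There is a finite set $\Phi\subset\pi_0\setminus\{1\}$ with the following
property. Let $N_i\lhd H_i$ be disjoint from $\Phi$, and let $N$ be the
normal closure of $\bigcup N_i$ in $\pi_0$. Then
\begin{enumerate}
\item[(a)] $N\cap H_i=N_i$ for every $i$;
\item[(b)] $\pi_0/N$ is hyperbolic if all the groups $H_i/N_i$ are;
\item[(c)] $N$ is the free product of the groups $gN_ig^{-1}$, where
$1\le i\le r$ and $g$ runs over a suitable set of representatives of
$\pi_0/H_iN$.
\end{enumerate}
\end{propo}

The lattice $\pi_0$ is residually finite. Fix a normal subgroup $\pi$ of
finite index that misses $\Phi$, and from now on let $X=\B/\pi$. Take
$N_i=H_i\cap\pi$ for the $Z$-discs and $N_i=1$ for the $E$-discs. Then
$N\le\pi$, and $N$ is generated by the stabilizers $\pi_\Delta\le\pi$ of
the $Z$-discs $\Delta$. By (c), there is a set $\mathcal T$ of $Z$-discs,
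one from each $N$-orbit, such that
\begin{equation}\label{free}
N=\mathop{\ast}_{\Delta\in\mathcal T}\pi_\Delta\,.
\end{equation}
Put $\Gamma=\pi/N$ and $Y=\B/N$. Then $Y\to X$ is a Galois covering with
group $\Gamma$. The preimage in $Y$ of a divisor $D$ is denoted by $D_Y$.
The irreducible components of $Z_Y$ are the compact curves
$\Delta/\pi_\Delta$, $\Delta\in\mathcal T$. By (a), the components of
$E_Y$ are discs.

\begin{lemma}\label{gamma}
The group $\Gamma$ is torsion-free and hyperbolic, and its nontrivial
conjugacy classes are infinite.
\end{lemma}

\proof
It is hyperbolic by Proposition \ref{filling}(b). Attach to $Y$ a cone
over each irreducible component of $Z_Y$. We get a simply connected
$4$-dimensional complex $Y^+$. The group $\Gamma$ acts freely on it,
since each of these components maps isomorphically to its image in $X$.

The space $Y$ and the curves are aspherical. So by (\ref{free}) the map
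$$\bigoplus_{\Delta\in\mathcal T}H_j(\Delta/\pi_\Delta)\to H_j(Y)$$
is an isomorphism for all $j\ge1$. By the Mayer--Vietoris sequence,
$H_j(Y^+)=0$ for $j\ge2$. Thus $Y^+$ is contractible and $\Gamma$ is
torsion-free.

The group $\Gamma$ is not cyclic, as it contains the fundamental group of
a component of $E$. Centralizers of nontrivial elements in a torsion-free
hyperbolic group are cyclic, so here they have infinite index. \qed

Choose a holomorphic function $f$ on $\B$ whose divisor is the sum of the
$E$-discs. This is possible because $\B$ is Stein and contractible. Let
$$\hat\pi=\{(\gamma,\varphi):\ \gamma\in\pi,\ \varphi\in\cO(\B),\
f\circ\gamma=e^{\varphi}f\}\,.$$
This is a group of transformations
$(x,w)\mapsto(\gamma x,w+\varphi(x))$ of $\B\times\C$. It is a central
extension of $\pi$ by the infinite cyclic group generated by
$z=(1,2\pi i)$. It preserves
$$\hat\B=\{(x,w):\ e^w=f(x)\}\,,$$
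and $\hat\B\to X\setminus E$ is a Galois covering with group $\hat\pi$.

The function $f$ has no zero on a $Z$-disc $\Delta$. So the preimage of
$\Delta$ in $\hat\B$ consists of disjoint copies of $\Delta$, permuted
simply transitively by $\langle z\rangle$. Since $z$ is central, all
these copies have the same stabilizer $\hat\pi_\Delta$. It maps
isomorphically onto $\pi_\Delta$. Let $\hat N$ be the subgroup generated
by all the $\hat\pi_\Delta$. It is normal, because
$g\hat\pi_\Delta g^{-1}=\hat\pi_{g\Delta}$.

\begin{lemma}
The projection $\hat N\to N$ is an isomorphism.
\end{lemma}

\proof
By (\ref{free}), the isomorphisms $\pi_\Delta\to\hat\pi_\Delta$,
$\Delta\in\mathcal T$, extend to a homomorphism $s:N\to\hat N$. It is a
section of the projection. Every $Z$-disc has the form $\gamma\Delta$
with $\gamma\in N$ and $\Delta\in\mathcal T$, and
$\hat\pi_{\gamma\Delta}=s(\gamma)\hat\pi_\Delta s(\gamma)^{-1}$ lies in
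$s(N)$. So $s$ is onto. \qed

The group of Theorem \ref{t2} is $G=\hat\pi/\hat N$. By the lemma we
have a central extension
$$1\to\langle z\rangle\cong\Z\to G\to\Gamma\to1\,.$$
In particular $G$ is torsion-free and finitely presented. The space
$\hat Y=\hat\B/\hat N$ is a Galois covering of $X\setminus E$ with group
$G$, and $\hat Y/\langle z\rangle=Y\setminus E_Y$. This covering is
trivial over each irreducible component of $Z$.

\section{A matrix from thickened curves}\label{matrix}
Let $L$ be a line bundle on $X$ defined over $\overline\Q$, and let
$m\ge1$. Write $I_C$ for the ideal sheaf of an irreducible component $C$
of $Z$. At each node $p$ of $Z$, call the two components $C_p^+$ and
$C_p^-$. Put
$$V_C=H^0(X,L\otimes\cO_X/I_C^m)\,,\qquad
V_p=\bigl(L\otimes\cO_X/(I_{C_p^+}^m+I_{C_p^-}^m)\bigr)_p\,.$$
These spaces are finite dimensional. Let $V^0=\bigoplus_C V_C$ and
$V^1=\bigoplus_p V_p$, and let $r_p^\pm:V_{C_p^\pm}\to V_p$ be the
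restriction maps. At a node we have the exact sequence
$$0\to\cO/(x^my^m)\to\cO/(x^m)\oplus\cO/(y^m)\to\cO/(x^m,y^m)\to0\,.$$
So a section of $L$ on the non-reduced curve $mZ$ is the same as a family
of vectors in the spaces $V_C$ that agree in the spaces $V_p$. The same
holds in every covering.

Choose lifts $\hat C$ and $\hat p$ to $\hat Y$ of all components and
nodes. Define $g_p^\pm\in G$ by $\hat p\in g_p^\pm\hat C_p^\pm$. For a
function $u=(u_C):G\to V^0$ let
\begin{equation}\label{delta}
(\delta u)_p(g)=r_p^+u_{C_p^+}(gg_p^+)-r_p^-u_{C_p^-}(gg_p^-)\,.
\end{equation}
Think of $u_C(g)$ as a section on the thickening of $g\hat C$. Then the
solutions of $\delta u=0$ are exactly the sections of $L$ on the preimage
of $mZ$ in $\hat Y$. The maps $r_p^\pm$ are defined over $\overline\Q$.
So in suitable bases $\delta$ is a finite matrix over $\Bbbk[G]$, for
some number field $\Bbbk\subset\C$. Here the group ring acts by right
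translations. Until Section \ref{last} we take
$$L=\cO_X(4Z),\qquad m=5\,.$$

For real $t$ let $\ell^2_t$ be the Hilbert space of functions
$u:G\to\C$ such that $u(zg)=e^{2\pi it}u(g)$ and $|u|$ is square summable
on $\Gamma$. It depends only on $t$ modulo $1$. The left translations
generate a finite von Neumann algebra on $\ell^2_t$, a twisted group
algebra of $\Gamma$. Let $\dim_t$ be the dimension of its Hilbert
modules, so that $\dim_t\ell^2_t=1$. It is additive on short exact
sequences of bounded $G$-maps. Put
$$d(t)=\dim_t\Ker\bigl(\delta:\ell^2_t\otimes V^0\to
\ell^2_t\otimes V^1\bigr)\,.$$

Fourier expansion along $\langle z\rangle$ gives
$\ell^2(G)=\int_0^1\ell^2_t\,dt$. A measurable set $I\subset(0,1)$
defines a central projection $1_I$ of trace $|I|$ in the group von
Neumann algebra $\cN(G)$, and
\begin{equation}\label{integral}
\dim_G(1_I\Ker\delta)=\int_Id(t)\,dt\,.
\end{equation}

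\section{Square integrable holomorphic sections}
Theorems \ref{t1} and \ref{t2} rest on the following formula, which we
prove in this section.

\begin{propo}\label{main}
For $0<t<1$ we have $d(t)=18\nu+\frac{\nu}{2}\,t(1-t)$.
\end{propo}

First we define line bundles $L_\beta$ on $Y$ that play the role of
$\cO(4Z-\beta E)$ for real $\beta$. Fix Hermitian metrics on $L$ and on
$\cO_X(E)$, and let $\sigma$ be the canonical section of $\cO_X(E)$. Then
$|f|/|\sigma|$ is a smooth positive function on $\B$. Give the pullback
of $L$ to $\B$ the metric
$$|v|_\beta=|v|\,\bigl(|f|/|\sigma|\bigr)^\beta\,.$$
Let $(\gamma,\varphi)\in\hat\pi$ pull back its sections by the rule
$v\mapsto e^{\beta\varphi}\,(v\circ\gamma)$. This action is holomorphic
and preserves the metric. Dividing by $\hat N\cong N$ we get a Hermitian
holomorphic line bundle $L_\beta$ on $Y$ with an action of $G$. It has
the following properties.
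\begin{itemize}
\item Its Chern form descends to $X$ and has class
$c(L_\beta)=4Z-\beta E$.
\item Multiplication by $f$ identifies $L_{\beta+1}$ with $L_\beta(-E)$.
\item Away from $E_Y$, the substitution $u=ve^{\beta w}$ identifies its
sections with the sections $u$ of $L$ on $\hat Y$ that satisfy
$u\circ z=e^{2\pi i\beta}u$. Here $|v|_\beta=|u|\,|\sigma|^{-\beta}$.
\end{itemize}

Below, $F$ is a bundle $L_\beta$ tensored with a line bundle from $X$,
and $\cH(F)$ is the space of its $L^2$ holomorphic sections on $Y$. We
write $\dim$ for $\dim_\beta$. The dimension of $\cH(F)$ is the integral
over $X$ of the invariant function $\sum|v_i|^2$, where $\{v_i\}$ is an
orthonormal basis. The same holds for sections on $E_Y$, with the
integral taken over $E$.

\begin{lemma}\label{dbar}
\begin{enumerate}
\item[(a)] If $c(F)-K_X$ is a K\"ahler class, then
$$\dim\cH(F)=\chi(\cO_X)+\tfrac12\,c(F)\cdot(c(F)-K_X)\,.$$
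\item[(b)] If $-c(F)$ is a K\"ahler class, then $\cH(F)=0$, and every
$\db$-closed $F$-valued $L^2$ form of type $(0,1)$ is $\db$ of an $L^2$
section.
\item[(c)] Suppose that $c(F)-K_X-sE$ is a K\"ahler class for some
$0\le s<1$. Then every $\db$-closed $F$-valued $(0,1)$-form $\eta$ with
$\int_Y|\eta|^2|\sigma|^{-2s}<\infty$ is $\db$ of an $L^2$ section.
\end{enumerate}
\end{lemma}

\proof
We may change the K\"ahler metric of $X$, and multiply the metric of $F$
by a smooth positive function on $X$. This changes neither the $L^2$
spaces nor the dimensions. So by the $\partial\db$-lemma on $X$ we may
assume in each case that the curvature form representing the given class
is the K\"ahler form.

The manifold $Y$ is complete. By the Bochner--Kodaira--Nakano identity,
the $\db$-Laplacian on $F$-valued $(0,q)$-forms is bounded below by a
positive constant, for $q\ge1$ in case (a) and for $q\le1$ in case (b)
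\cite[Chapters VII, VIII]{Dem}. This proves (b).

In case (a) it shows that $\dim\cH(F)$ is the $L^2$-index of the
Dolbeault complex. Atiyah's $L^2$-index theorem remains valid when the
deck group acts on the bundle only up to unitary scalars
\cite[Section 2.3]{Gromov}. It says that this index equals
$\int_X\mathrm{Td}(X)\,e^{c(F)}$, which is the stated number.

For (c) we use the following theorem \cite[VIII.6.1]{Dem}. Suppose that a
K\"ahler manifold of dimension $n$ admits some complete K\"ahler metric,
and that a Hermitian line bundle has curvature equal to the K\"ahler
form. Then every $\db$-closed $L^2$ form of type $(n,1)$ with values in
this bundle is $\db$ of an $L^2$ form. The manifold $Y\setminus E_Y$ has
a complete K\"ahler metric, pulled back from one of Poincar\'e type on
$X\setminus E$. Apply the theorem to $F\otimes K_Y^{-1}$, with its metric
multiplied by $|\sigma|^{-2s}$. The solution is also $L^2$ without the
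weight. Therefore the equation remains valid across $E_Y$
\cite[VIII.7.3]{Dem}. \qed

Let $\cH(E,L_\beta)$ be the space of $L^2$ holomorphic sections of
$L_\beta$ on $E_Y$. Let $\cH(5Z,L_\beta)$ be the kernel of $\delta$ on
$\ell^2_\beta\otimes V^0$. By the third property above, the latter
consists of the square summable sections of $L_\beta$ on $5Z_Y$.

\begin{lemma}\label{extension}
Let $D=E$ or $D=5Z$. Restriction is a bounded $G$-map
$\cH(L_\beta)\to\cH(D,L_\beta)$ with kernel $\cH(L_\beta(-D))$. It is
onto if $L_\beta(-D)$ satisfies the hypothesis of part (b) or of part (c)
of Lemma \ref{dbar}.
\end{lemma}

\proof
Cover $X$ by finitely many small coordinate polydiscs, none of which
meets both $Z$ and $E$, such that in each of them $D$ is given by a
monomial $x^ay^b$, possibly $1$. Let $\{U_j\}$ be the family of all their
lifts to $Y$. Trivialize $L_\beta$ on one lift of each polydisc, and
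transport these trivializations by $G$. They are well defined up to
constants of modulus one. Hence all local estimates below are uniform in
$j$.

Restriction is bounded by the Cauchy estimates. If a holomorphic function
is divisible by $x^ay^b$, then the quotient is bounded on a compact set
by a constant times the supremum of the function on a slightly larger
set. This identifies the kernel.

Let $v\in\cH(D,L_\beta)$. On $U_j$ it has a unique holomorphic extension
$v_j$ whose Taylor series contains no multiple of $x^ay^b$. Fix a compact
subset of each polydisc. The suprema of the $|v_j|$ on the lifts of these
sets are square summable. For $D=E$ this follows from the mean value
inequality. For $D=5Z$ it holds because $v_j$ is obtained from at most
two of the vectors $u_C(g)$ by one of finitely many linear maps.

Let $\{\rho_j\}$ be a partition of unity subordinate to $\{U_j\}$ and
lifted from $X$. Put $v'=\sum\rho_jv_j$, a smooth $L^2$ section. On $U_j$
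we have
$$v'-v_j=\sum_k\rho_k\,(v_k-v_j)\,,\qquad
\eta:=\db v'=\sum_k\db\rho_k\,(v_k-v_j)\,,$$
and each $v_k-v_j$ is a holomorphic section of $L_\beta(-D)$. So $\eta$
is a smooth $\db$-closed form with values in $L_\beta(-D)$. By the
division estimate, its suprema over the translates of a fundamental
domain are square summable. For $s<1$ the function $|\sigma|^{-2s}$ is
integrable on $X$, and hence $\int_Y|\eta|^2|\sigma|^{-2s}<\infty$.

By Lemma \ref{dbar}, $\eta=\db v''$ for an $L^2$ section $v''$ of
$L_\beta(-D)$. Then $v'-v''\in\cH(L_\beta)$. On $U_j$ the difference
$v'-v''-v_j$ is a $\db$-closed, locally $L^2$ section of $L_\beta(-D)$,
so it is a holomorphic section of that bundle. Thus $v'-v''$ restricts to
$v$. \qed

\begin{lemma}\label{disc}
If $\beta\le1$ then $\cH(E,L_\beta)=0$. If $\beta>1$ then
$\dim\cH(E,L_\beta)=(\beta-1)\nu$.
\end{lemma}

\proof
Let $E'$ be a component of $E$. By adjunction and Lemma \ref{surface},
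$\deg K_{E'}=-2E'^2$, while $c(L_\beta)\cdot E'=-\beta E'^2$. Give $E$
its metric of curvature $-1$. Its area is then $4\pi\nu$. After
multiplying the metric of $L_\beta$ by a function on $E$, we may assume
that its curvature on $E_Y$ is $\beta/2$ times that of the canonical
bundle.

Each component of $E_Y$ is a disc. On it the $L^2$ holomorphic sections
are therefore the holomorphic functions $h$ with
$$4\int_{|\zeta|<1}|h(\zeta)|^2\,(1-|\zeta|^2)^{\beta-2}\,dA<\infty\,,$$
where $dA$ is Euclidean area. If $\beta\le1$, this forces $h=0$. If
$\beta>1$, the function $\sum|v_i|^2$ is constant by homogeneity, and its
value at the origin is $(\beta-1)/4\pi$. Now integrate over $E$. \qed

\noindent{\it Proof of Proposition \ref{main}.}
The class $c(L_{3+t})-K_X=Z-tE$ is K\"ahler. By Lemma \ref{dbar}(a),
$$\dim\cH(L_{3+t})=5\nu+\tfrac12\bigl(4Z-(3+t)E\bigr)\cdot(Z-tE)
=17\nu-\tfrac\nu2\,t(3+t)\,.$$
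The bundle $L_{3+t}$ satisfies the hypothesis of Lemma \ref{dbar}(c) with
$s=0$. The bundle $L_{2+t}$ satisfies it with $s=1-\frac t2$, since then
the class in question is $Z-\frac t2E$. Apply Lemmas \ref{extension} and
\ref{disc} with $D=E$, for $\beta=2+t$ and for $\beta=1+t$. We get
$$\dim\cH(L_{1+t})=\dim\cH(L_{3+t})+(1+t)\nu+t\nu
=18\nu+\tfrac\nu2\,t(1-t)\,.$$
For $\beta=t$ and $\beta=t-1$ the space $\cH(E,L_\beta)$ is zero. So
$$\cH(L_{t-1})\cong\cH(L_t)\cong\cH(L_{1+t})\,.$$
Finally, $-c(L_{t-1}(-5Z))=Z-(1-t)E$ is a K\"ahler class. By Lemmas
\ref{dbar}(b) and \ref{extension}, the restriction map
$\cH(L_{t-1})\to\cH(5Z,L_{t-1})$ is a bounded bijection. The dimension of
its target is $d(t)$. \qed

\noindent{\it Remark.}
The group $G/\langle z^k\rangle$ is hyperbolic, and the orders of its
finite subgroups divide $k$. Over this group the common kernel of
$\delta$ and $z-e^{2\pi i/k}$ has dimension $d(1/k)/k$. For $k>\nu$ this
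number is not in $\frac1k\Z$. So the strong Atiyah conjecture with
algebraic coefficients also fails for a hyperbolic group with torsion.

\section{The proof of Theorems \ref{t2} and \ref{t1}}
The matrix $\delta$ has coefficients in a number field, so we still have
to descend to $\Q$.

\medskip\noindent{\it Proof of Theorem \ref{t2}.}
Suppose that all matrices over $\Z[G]$, and hence over $\Q[G]$, have
kernels of integer dimension. Let $\cU(G)$ be the algebra of operators
affiliated with $\cN(G)$. By a lemma of Linnell, our assumption implies
that there is a skew field $\cD$ with $\Q[G]\subset\cD\subset\cU(G)$
(see \cite{Linnell}, \cite[Lemma 10.39]{Lueck2}, and \cite{Schick} for
subfields of $\C$).

The extension $\Bbbk/\Q$ is finite and separable, so
$\cD\otimes_\Q\Bbbk$ is a semisimple Artinian ring. So is its image in
$\cU(G)$, which contains $\Bbbk[G]$. Let $M_n(\cD')$ be a simple factor
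of this image, where $\cD'$ is a skew field, and let $\ep\ne0$ be its
unit.

The idempotent $\ep$ commutes with $G$. Hence the projections onto its
kernel and its range are central in $\cN(G)$, and $\ep$ is itself a
central projection. The Fourier coefficients of a central element are
supported on the finite conjugacy classes. By Lemma \ref{gamma} these
classes lie in $\langle z\rangle$. Thus $\ep=1_J$ for a set
$J\subset(0,1)$ of positive measure.

Multiplying by invertible matrices over $M_n(\cD')$, we can bring
$\ep\delta$ to a matrix over $\cD'$ with $r$ diagonal entries $1$ and all
other entries $0$. Let $I\subset J$ be measurable. The $n$ diagonal
matrix units of $M_n(\cD')$, multiplied by $1_I$, are equivalent
orthogonal idempotents with sum $1_I$. So each of them has von Neumann
rank $|I|/n$, and $1_I\delta$ has rank $r|I|/n$. By (\ref{integral}),
$$d(t)=\dim_\C V^0-\frac rn\qquad\mbox{for almost all }t\in J\,.$$
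But by Proposition \ref{main} the function $d$ takes each value at most
twice on $(0,1)$. This is a contradiction. \qed

\begin{lemma}\label{irr}
There are a finitely generated, recursively presented, torsion-free group
$\Lambda$ and a matrix over $\Z[\Lambda]$ whose kernel has irrational
dimension.
\end{lemma}

\proof
Take $A$ from Theorem \ref{t2}. Let $W_i\subset\Ker A$ consist of the
vectors whose first $i$ coordinates vanish. Each $W_i$ is the kernel of a
matrix over $\Z[G]$. The $i$-th coordinate maps $W_{i-1}$ onto a subspace
of $\ell^2(G)$ whose closure has dimension
$\tau=\dim_GW_{i-1}-\dim_GW_i$. These differences add up to a
non-integer, so we can fix $i$ with $0<\tau<1$. If $\tau$ is irrational,
we take $\Lambda=G$. Assume now that it is rational.

Let $p$ be an odd prime at which $\tau$ is a unit. For $k=(p-1)p^j$ we
have $v_p(1-\tau^k)=v_p(1-\tau^{p-1})+j$. Choose $j$ so that this
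valuation is odd and $\alpha=1-\tau^k>\frac13$.

The space $W=W_{i-1}^{\otimes k}$ is the kernel of a matrix over
$\Z[G^k]$. It has a coordinate map $c:W\to\ell^2(G^k)$ whose image has
closure of dimension $\tau^k$. Let $\Pi\in\cN(G^k)$ be the projection
onto this closure.

Let $\mathbf F$ be the free group on $a,b$. Take one copy of $G^k$ for
each edge $y$ of its Cayley tree, and put
$$\Lambda=\Bigl(\bigoplus_yG^k\Bigr)\rtimes\mathbf F\,.$$
This group is finitely generated, recursively presented and torsion-free.
Let $W_y$ and $\Pi_y$ be induced to $\Lambda$ from the copy at $y$. We
denote the edges $(1,a)$ and $(1,b)$ simply by $a$ and $b$. The equations
$$(a-1)u=c(v_a),\quad(b-1)u=c(v_b),\qquad
u\in\ell^2(\Lambda),\ v_a\in W_a,\ v_b\in W_b\,,$$
define the kernel of a matrix over $\Z[\Lambda]$. By additivity of
dimension, this kernel has dimension $2(\dim W-\tau^k)+\theta$, where
$$\theta=\dim_\Lambda\{u:\ (1-\Pi_a)(a-1)u=(1-\Pi_b)(b-1)u=0\}\,.$$
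If $\dim W$ is irrational we are done, so it is enough to show that
$\theta$ is irrational.

The projections $1-\Pi_y$ commute and are independent, with trace
$\alpha$. Together with $\mathbf F$ they generate the crossed product of
Bernoulli bond percolation with parameter $\alpha$ on the $4$-regular
tree, with its usual trace. In this algebra the equations defining
$\theta$ say that an $\ell^2$-function on the tree is constant on each
open cluster. So $\theta=\mathbb E(1/|\mathcal C|)$, where $\mathcal C$
is the cluster of the root $o$.

Let $q$ be the probability that a given edge at $o$ is not the first edge
of an infinite open ray. Then $q=1-\alpha+\alpha q^3$, and $q<1$ because
$\alpha>\frac13$. Hence
$$q^2+q=s,\qquad s=\frac{\tau^k}{1-\tau^k}\,.$$
The discriminant $1+4s=(1+3\tau^k)/(1-\tau^k)$ has odd valuation at $p$,
so $q$ is irrational. On a finite tree the numbers $1-\frac12\deg x$ add
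up to $1$. So by the mass transport principle
$$\theta=\mathbb E\Bigl[\bigl(1-\tfrac12\deg_{\mathcal C}o\bigr)
1_{|\mathcal C|<\infty}\Bigr]=q^4-2\alpha q^6=\alpha q^4(1+q-q^2)\,.$$
Reducing by $q^2=s-q$, we find that
$\theta\in\alpha(s+1)(4s+1)\,q+\Q$. This number is irrational. \qed

\noindent{\it Proof of Theorem \ref{t1}.}
Every finitely generated, recursively presented, torsion-free group
embeds in a finitely presented torsion-free group. This is Higman's
theorem in the form of \cite[Theorem 2.2]{Chiodo}. Embed $\Lambda$ in
such a group $\Lambda'$. Induction to $\Lambda'$ does not change the
dimension of the kernel in Lemma \ref{irr}.

Take a finite presentation complex of $\Lambda'$ and wedge on
$2$-spheres. Then attach $3$-cells along the $\Z[\Lambda']$-linear
combinations of these spheres that the matrix prescribes. The third
boundary operator of the universal covering is our matrix, and there are
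no $4$-cells. So $b_3^{(2)}$ is the dimension of its kernel. Let $K$ be a
finite simplicial complex of the same homotopy type. \qed

\section{The proof of Theorem \ref{t3}}\label{last}
Here we need no twisting, so we regard (\ref{delta}) as a matrix over
$\Bbbk[\Gamma]$. We take $m=9$. Let $V^0,V^1,\delta$ be the data of
Section \ref{matrix} for $L=\cO_X(4Z)$, and let $W^0,W^1,\delta'$ be the
data for $L^2$. Sections can be multiplied componentwise, and restriction
respects products. So $\delta u=\delta u'=0$ implies $\delta'(uu')=0$.

\begin{lemma}\label{rigid}
There is a square summable solution of $\delta u=0$ with $u^2\ne0$. The
equation $\delta'u=0$ has no nonzero finitely supported solution.
\end{lemma}

\proof
By Lemma \ref{dbar}(a) there is a nonzero $v\in\cH(L_4)$. We have
$\cH(L_4)\subset\cH(L_0)\subset\cH(L_{-1})$, where $L_0$ is the pullback
of $L$. By Lemma \ref{dbar}(b), $\cH(L_{-1}(-5Z))=0$. So $v$ vanishes to
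order at most $4$ along some component of $Z_Y$, and $v^2$ is not zero on
$9Z_Y$. This proves the first statement.

Suppose that $L^2$ has a nonzero section on $9Z_Y$ supported on finitely
many components. Let $a_C\in\{0,\dots,9\}$ be its order of vanishing
along a component $C$ of $Z_Y$. Then $D=\sum(9-a_C)C$ is a nonzero
compact effective divisor. If $a_C<9$, the leading term along $C$ is a
nonzero section of $L^2(-\sum a_{C'}C')=\cO(D-Z_Y)$ on $C$. Hence
$D\cdot C\ge Z_Y\cdot C>0$, and so $D^2>0$.

Represent $D$ by a compactly supported closed real $(1,1)$-form, and let
$h$ be its $L^2$ harmonic part. Since $Y$ is complete and K\"ahler, $h$
has type $(1,1)$ and $D^2=\int_Yh\wedge h$. The trace of $h$ is an $L^2$
harmonic function, so it is zero, as $Y$ has infinite volume. Thus $h$ is
anti-self-dual and $D^2=-\|h\|^2\le0$, a contradiction. \qed

Enlarge $\Bbbk$ so that it is not real and all the data, including the
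product, are defined over it. Regard the $\Bbbk$-forms of the four spaces
as vector spaces over $\Q$, and choose bases. After multiplying by
positive integers, $\delta$, $\delta'$ and the product $V^0\times
V^0\to W^0$ have integer coefficients. From now on we extend scalars from
$\Q$ to $\R$. The original complex data form a direct factor of the
result. So the $\ell^2$-kernel $\cK$ of $\delta$ still contains a vector
$u_0$ with $u_0^2\ne0$. Fix a coordinate functional $\ell$ on $W^0$ such
that $\ell(u_0(g)^2)\ne0$ for some $g\in\Gamma$.

A bounded family $\kappa=(\kappa_g)_{g\in\Gamma}$ of functionals on $W^0$
defines bounded operators $Q_\kappa$ and $M_\kappa$ by
$$\langle Q_\kappa u,u'\rangle=\sum_g\kappa_g\bigl(u(g)u'(g)\bigr)\,,
\qquad M_\kappa=\begin{pmatrix}Q_\kappa&\delta^T\\ \delta&0\end{pmatrix}.$$
Let $P$ be the projection onto $\cK$. For $u,u'\in\cK$ the product $uu'$
is an $\ell^1$-solution of $\delta'(uu')=0$. Therefore
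\begin{equation}\label{ghost}
PQ_\kappa P=0\quad\mbox{if $\kappa=\delta'^T\xi$ with $\xi$ bounded.}
\end{equation}
If $\kappa$ is random with a $\Gamma$-invariant law, we measure
dimensions in the corresponding crossed product. Block elimination over
the affiliated operators gives
\begin{equation}\label{block}
\dim\Ker M_\kappa=\dim\Ker\delta^T+\dim\cK
-\mathrm{rank}\,(PQ_\kappa P)\,.
\end{equation}

Let $\ep_g\in\{0,1\}$, $g\in\Gamma$, be independent fair bits. With
probability at least $\frac12$ we have
$\langle Q_{\ep\ell}u_0,u_0\rangle\ne0$. Hence
$r=\mathrm{rank}\,(PQ_{\ep\ell}P)$ is positive.

By Lemma \ref{rigid}, $\delta'$ is injective on finitely supported
integer vectors. By Pontryagin duality, $\delta'^T$ is surjective on
arbitrary vectors with entries in $\R/\Z$. So for $0<\la\le1$ the
solutions $\xi$ of
$$\delta'^T\xi\equiv\la\,\ep\ell\pmod{\Z}$$
form a coset of a compact group. Given $\ep$, choose $\xi$ according to
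the Haar measure of this coset, and lift its entries to $[0,1)$. The law
of $(\ep,\xi)$ is $\Gamma$-invariant. Put
$$\kappa^\la=\delta'^T\xi-\la\,\ep\ell\,.$$
The entries of $\kappa^\la$ are integers, bounded independently of $\la$.
By (\ref{ghost}), $PQ_{\kappa^\la}P=-\la PQ_{\ep\ell}P$, which has rank
$r$.

Choose $\la_n\to0$ such that the laws of $(\xi,\kappa^{\la_n})$ converge
weakly. The limit $(\xi,\kappa^0)$ is invariant, $\xi$ has entries in
$[0,1]$, and $\kappa^0=\delta'^T\xi$. By (\ref{ghost}) and (\ref{block}),
\begin{equation}\label{jump}
\dim\Ker M_{\kappa^0}=\dim\Ker M_{\kappa^{\la_n}}+r
\qquad\mbox{for all }n\,.
\end{equation}

It remains to turn these matrices into complexes. At each vertex $g$ of a
Cayley graph of $\Gamma$, attach one $2$-sphere for each row of
$M_\kappa$ at $g$. For each column at $g$, attach a $3$-cell along the
sum of spheres that the column prescribes, joined to $g$ by fixed paths.
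Up to translation the column depends only on $\kappa_g$, which has
finitely many possible values. So we can fix one simplicial model for
each kind of cell.

We obtain $\Gamma$-invariant random complexes with a common degree bound,
whose harmonic $\ell^2$-chains of degree $3$ are identified with
$\Ker M_\kappa$. Bias the law by the number of vertices that belong to
the site $1\in\Gamma$, and choose one of them uniformly as the root. This
gives unimodular random complexes $K^n$ and $K$, for $\kappa^{\la_n}$ and
$\kappa^0$ respectively, and $K^n$ converges locally to $K$. For each of
them $\beta_3$ is $\dim\Ker M_\kappa$ divided by the expected number of
vertices per site. These expectations converge. So by (\ref{jump}),
$\lim_n\beta_3(K^n)<\beta_3(K)$. \qed

\end{document}
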